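\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\title[Bounded cohomology of big mapping class groups]{Quasimorphisms and bounded cohomology of big mapping class groups: a classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Cc}{\mathcal{C}}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\pos}{pos}

\begin{document}

\begin{abstract}
We determine the orientable surfaces of infinite type whose mapping class group has a non trivial quasimorphism, those for which its second bounded cohomology vanishes, and those for which it is boundedly acyclic. No assumption is made on the space of ends. For the plane minus a Cantor set, the Loch Ness monster and Jacob's ladder, the bounded cohomology has infinite dimension in every degree at least $2$; the first two groups have non trivial quasimorphisms and the third has none. For the sphere minus a Cantor set, the bounded cohomology vanishes in degrees $2$ and $3$ and has infinite dimension in degree $5$.
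\end{abstract}

\maketitle

\section{Introduction}

\subsection{Big mapping class groups and non displaceable subsurfaces}

Let $\Sigma$ be a connected oriented surface of infinite type, without boundary, and let $G=\MCG(\Sigma)$ be its mapping class group. Homeomorphisms preserve the orientation, groups are discrete, and cohomology has real coefficients. We write $\tilde Q(G)$ for the space of homogeneous quasimorphisms on $G$ modulo morphisms. It is the kernel of $H^2_b(G)\to H^2(G)$. A group is \emph{boundedly acyclic} if its bounded cohomology vanishes in all positive degrees.

Answering a question of Calegari \cite{Cal}, Juliette Bavard \cite{Bav} showed that $\tilde Q(G)$ has infinite dimension when $\Sigma$ is the plane minus a Cantor set. After extensions by Bavard \& Walker \cite{BW} and Rasmussen \cite{Ras}, Horbez, Qing \& Rafi \cite{HQR} obtained infinite dimensional $H^2_b(G)$ whenever $\Sigma$ has a \emph{non displaceable} subsurface of finite type, that is, one which meets its image under every homeomorphism (Mann \& Rafi \cite{MR}). They also proved a converse for continuous actions on hyperbolic spaces, assuming that the ends are tame and that $G$ is generated by a coarsely bounded set. In the opposite direction, bounds on commutator length rule out non trivial quasimorphisms for several families of surfaces: see Calegari \cite{Cal}, Malestein \& Tao \cite{MT} and Vlamis \cite{Vla}.

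We treat here all surfaces. It turns out that non displaceable subsurfaces are not the only source of quasimorphisms.

\subsection{Chains of surfaces}

Given a surface $D$, possibly compact, we denote by $\#_\Z D$ and $\#_\N D$ the connected sums of copies of $D$ arranged along a line and along a half-line.

\begin{definition}
The surface $\Sigma$ is \emph{translatable} if $\Sigma\cong\#_\Z D$ for some $D$. It is \emph{telescoping} if $\Sigma\cong\#_\N D$ or $\Sigma\cong\#_\Z D$ for some $D$ such that $D\#D\cong D$.
\end{definition}

The first word is due to Schaffer-Cohen \cite{SC}. The second is borrowed from \cite{MR,Vla}, where the definitions are phrased differently. Jacob's ladder, the chain $\#_\Z$ of tori, is translatable and not telescoping. The Loch Ness monster, the chain $\#_\N$ of tori, is neither. The sphere minus a Cantor set is both.

\subsection{Quasimorphisms}

\begin{theo*}[\ref{thm-qm}]
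If $\Sigma$ is translatable or telescoping, then $\tilde Q(G)=0$. In all other cases $\tilde Q(G)$ has infinite dimension.
\end{theo*}

Equivalently, stable commutator length vanishes identically on $[G,G]$ exactly for the translatable and the telescoping surfaces. The theorem gives non trivial quasimorphisms for the Loch Ness monster, although every compact subset of this surface is displaceable. Their construction uses the axiom of choice.

\subsection{Bounded cohomology}

\begin{theo*}[\ref{thm-all}]
If $\Sigma$ is not telescoping, then $H^n_b(G)$ has infinite dimension for every $n\geq2$.
\end{theo*}

This applies in particular to the group studied in \cite{Bav}. The corresponding statement for free groups is open in degrees $n\geq4$ (see \cite{Bra}).

\begin{theo*}[\ref{thm-tel}]
Let $\Sigma$ be telescoping.
\begin{enumerate}
\item If $\Sigma\#\Sigma\not\cong\Sigma$, then $G$ is boundedly acyclic.
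\item If $\Sigma\#\Sigma\cong\Sigma$, then $H^2_b(G)=H^3_b(G)=0$, and $H^n_b(G)$ has infinite dimension for $n=5$ and for every $n\geq7$.
\end{enumerate}
\end{theo*}

Thus $H^2_b(G)=0$ if and only if $\Sigma$ is telescoping, and $G$ is boundedly acyclic if and only if moreover $\Sigma\#\Sigma\not\cong\Sigma$. An example of (1) is $\#_\N D$, where $D$ is the connected sum of the sphere minus a Cantor set and of the surface with a Cantor set of ends, all non planar. We do not know whether $H^4_b(G)$ and $H^6_b(G)$ vanish in case (2). These are the only degrees, for any surface, in which vanishing is left undecided.

\subsection{Ideas of proofs}

\subsubsection{Poles}
If all compact sets are displaceable, then $\Sigma$ has one, two or infinitely many distinguished ends, near which everything else can be moved. This is close to the analysis of \cite{MR}; we give a direct proof in Section~\ref{sec-poles}.

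\subsubsection{Vanishing}
In Section~\ref{sec-van}, an infinite repetition argument kills the quasimorphisms of translatable surfaces. For telescoping surfaces we apply a criterion of Fournier-Facio, Monod \& Nariman \cite{FMN} to a version of their fat spheres.

\subsubsection{Extension of cocycles}
In Section~\ref{sec-ext}, we sum a cocycle of a free group over a family of pairwise overlapping subsurfaces. This combines the method of Frigerio, Pozzetti \& Sisto \cite{FPS} with the subsurface projections of \cite{BBF,BBFS,HQR}. We reach all degrees through external products, as L\"oh \cite{Loh} and Brandenbursky \cite{Bra} do for other groups.

\subsubsection{Classes at infinity}
In Section~\ref{sec-non}, we average these sums over families escaping to an end. Domat \& Dickmann \cite{Dom} used sequences of quasimorphisms attached to such families to show that some big mapping class groups are not perfect; see also \cite{BDR}.

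\subsubsection{The sphere minus a Cantor set}
Here no overlapping family is invariant, but every triple of ends determines one. In Section~\ref{sec-cantor}, we assemble the corresponding sums into one cocycle. This is possible in degree $3$, because volume cocycles can be made to vanish on thin simplices.

\section{First study of the surfaces whose compact sets are displaceable}\label{sec-poles}

\subsection{Preliminaries}

\subsubsection*{Types}
A \emph{subsurface} is a closed connected subset which is a surface with compact boundary. Its \emph{type} $[W]$ is the homeomorphism class of the surface obtained by capping its boundary with disks. Types form a commutative monoid under connected sum, which we write additively. We write $a\leq b$ if $b=a+r$ for some $r$. The classification of surfaces \cite{Ric} gives the following facts.
\begin{itemize}
\item[(T1)] Two subsurfaces with the same type and the same number of boundary curves are homeomorphic, and the homeomorphism can be prescribed on the boundary.
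\item[(T2)] We have $a\leq b$ if and only if the genus of $a$ is at most that of $b$ and the space of ends of $a$, with its non planar subset, is homeomorphic to a clopen subset of that of $b$. In particular $W\subset W'$ implies $[W]\leq[W']$.
\item[(T3)] Types add when we glue along a separating curve. Every decomposition $[W]=a+b$ arises this way, with any distribution of the boundary curves of $W$.
\end{itemize}

A \emph{block} is a subsurface bounded by two separating curves. A \emph{neighborhood} of an end $x$ is a subsurface with one boundary curve which has $x$ as an end. If $V$ lies in the interior of $U$ and both are neighborhoods of $x$, then $U-V$ denotes the block between them.

The \emph{holes} of a compact subsurface $K$ are the closures of its complementary components. We say that $K$ is \emph{standard} if each hole has one boundary curve and is not a disk, and if $K$ has genus at least $3$ or at least $5$ boundary curves. A surface of infinite type is exhausted by standard subsurfaces with non compact holes.

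\subsubsection*{Bounded cohomology}
We use freely the following facts (see \cite{Fri,Mon}). Bounded cohomology can be computed with alternating, or with normalized, cochains. Restriction to a normal subgroup with amenable quotient is injective. Finally $H^*_b(G;\ell^\infty(G/L))=H^*_b(L)$. A class is \emph{exact} if it vanishes in ordinary cohomology.

\subsubsection*{Rays of blocks}
For an end $x$, let $I(x)$ be the set of types $a$ such that every neighborhood $U$ of $x$ contains a neighborhood $V$ with $[U-V]=a$. By (T2) and (T3), it suffices that every $U$ contain a subsurface of type $\geq a$ not having $x$ as an end. The set $I(x)$ is closed under sums and under passing to smaller types. We say that $U$ is a \emph{$d$-ray} if it can be cut into a sequence of blocks of type $d$ converging to $x$.

\begin{lemma}\label{ray}
Let $U$ be a neighborhood of $x$ and let $d\in I(x)$. If the type of every block $U-V$ is at most some multiple of $d$, then $U$ is a $d$-ray.
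\end{lemma}

\begin{proof}
Let $U'$ be a $d$-ray with end $x'$. The blocks between neighborhoods of $x$ in $U$ have their types in $I(x')$, and symmetrically. Starting from $V_0=U$ and $V'_0=U'$, we can therefore choose decreasing neighborhoods with $[V_n-V_{n+1}]=[V'_n-V'_{n+1}]$, where $V_{n+1}$ is as small as we like for even $n$, and $V'_{n+1}$ is as small as we like for odd $n$. By (T1) this gives a homeomorphism $U\to U'$ sending $x$ to $x'$.
\end{proof}

\subsection{Poles}

A pair of ends $(x,y)$, possibly equal, is \emph{polar} if for all neighborhoods $U$ of $x$ and $V$ of $y$, some homeomorphism maps $\Sigma\setminus V$ into $U$. If $(x,y)$ is polar, then directly from the definition:
\begin{itemize}
\item $(y,x)$ is polar;
\item $(x',y)$ is polar for every $x'\in\overline{Gx}$;
\item $x\in\overline{Gz}$ for every end $z\neq y$.
\end{itemize}
We will meet three situations.
\begin{itemize}
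\item[(A)] $G$ fixes an end $x$, and $(x,x)$ is polar.
\item[(B)] $G$ preserves a set $\{x,y\}$ of two ends, and $(x,y)$ is polar.
\item[(C)] There is an end $x$ such that $(x,x)$ is polar and $|Gx|\geq3$.
\end{itemize}
In cases (A) and (B), we call $x$, respectively $x$ and $y$, the \emph{poles}. A subsurface having no pole as an end can be mapped into any neighborhood of a pole, and its image has no pole as an end. Hence $I(x)$ is exactly the set of types of such subsurfaces, and $I(x)=I(y)$ in case (B).

\begin{lemma}\label{caseC}
In case \emph{(C)}, the orbit $O=Gx$ is infinite, every neighborhood of a point of $O$ is a $[\Sigma]$-ray, and $\Sigma\#\Sigma\cong\Sigma$. The group $G$ is $k$-transitive on $O$ for every $k$. Moreover $\Sigma\cong\#_\N\Sigma$ with any point of $O$ as the end of the chain, and $\Sigma\cong\#_\Z\Sigma$ with any two points of $O$ as the ends of the chain.
\end{lemma}

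\begin{proof}
Two points of $O\setminus\{x\}$ can be mapped simultaneously into any neighborhood $U$ of $x$, so $x$ is not isolated in $O$. Choose two points of $O\setminus\{x\}$ with disjoint neighborhoods $U',U''\subset U$ not having $x$ as an end. A small neighborhood $V$ of $x$ can be mapped into $U'$, and $\Sigma\setminus V$ can be mapped into $U''$ by polarity. Hence $[\Sigma]\leq[U']+[U'']$, and $[\Sigma]\in I(x)$.

By Lemma~\ref{ray}, all neighborhoods of points of $O$ are $[\Sigma]$-rays. One of them is the complement of a disk, so they all have type $[\Sigma]$. Cutting $\Sigma$ along a curve which separates two points of $O$ gives $[\Sigma]=2[\Sigma]$ and the description as $\#_\Z\Sigma$. Cutting along a $k$-holed sphere which separates $k$ points of $O$ gives the transitivity.
\end{proof}

\begin{prop}\label{structure}
Assume that every compact subset of $\Sigma$ is displaceable and that $\Sigma$ is not telescoping. Then \emph{(A)} or \emph{(B)} holds, and $I(x)$ has no largest element. In case \emph{(B)}, if some $D\in I(x)$ has a multiple above each element of $I(x)$, then $\Sigma\cong\#_\Z D$ with the poles as ends of the chain.
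\end{prop}

\begin{proof}
Let $(K_n)$ be an exhaustion by standard subsurfaces with non compact holes, and let $g_n$ displace $K_n$. Let $U_n,V_n$ be the holes of $K_n$ such that $g_n(K_n)\subset U_n$ and $K_n\subset g_n(V_n)$. The connected set $g_n(\Sigma\setminus V_n)$ misses $K_n$, so it lies in $U_n$. Along a subsequence, $U_n$ and $V_n$ converge to ends $x$ and $y$. The pair $(x,y)$ is polar.

If $G$ preserves $\{x,y\}$, we are in case (A) or (B). Otherwise we may assume that $Gx$ contains some $z\notin\{x,y\}$. Then $y\in\overline{Gz}=\overline{Gx}$, so $(y,y)$ is polar. We get (A), (B) or (C) according to whether $Gy$ has one, two or more elements. Lemma~\ref{caseC} excludes (C).

The last assertion follows from Lemma~\ref{ray}, applied to both sides of a curve separating the poles. Finally, suppose that $b$ is a largest element of $I(x)$. Then $b=2b+r$ for some $r$, and $d=b+r$ is a largest element with $2d=d$. Lemma~\ref{ray} gives $\Sigma\cong\#_\N d$ in case (A) and $\Sigma\cong\#_\Z d$ in case (B), a contradiction.
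\end{proof}

We also call \emph{poles} the end $x$ of a chain $\#_\N D$ and the ends $x$, $y$ (at $+\infty$ and $-\infty$) of a chain $\#_\Z D$. We denote by $P$ the set of poles and by $G_P$ its pointwise stabilizer.

\begin{lemma}\label{alternative}
Let $\Sigma=\#_\Z D$, or let $\Sigma=\#_\N D$ with $D\#D\cong D$. If $\Sigma\#\Sigma\not\cong\Sigma$, then $G$ preserves $P$. Otherwise \emph{(C)} holds.
\end{lemma}

\begin{proof}
In $\#_\Z D$, translations show that $(x,y)$ is polar, and a half-turn exchanges $x$ and $y$. So $(x,x)$ is polar, and either $Gx=P$ or $|Gx|\geq3$.

In $\#_\N D$, let $W$ be the union of the first $n$ summands; it has type $D$. Every neighborhood of $x$ contains a subsurface $W'$ of type $D$ with one boundary curve, not having $x$ as an end. The complements of $W$ and $W'$ are $D$-rays by Lemma~\ref{ray}, so some homeomorphism maps $W$ to $W'$. Hence $(x,x)$ is polar, and every end other than $x$ has an infinite orbit. Again either $Gx=P$ or $|Gx|\geq3$.

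If $|Gx|\geq3$, then $\Sigma\#\Sigma\cong\Sigma$ by Lemma~\ref{caseC}. Conversely, if $\Sigma\#\Sigma\cong\Sigma$, then $\Sigma\cong\Sigma\#\Sigma\#\Sigma$ has three ends with the same germ of neighborhoods as $x$. Two ends with the same germ are exchanged by a homeomorphism, by (T1). So $|Gx|\geq3$.
\end{proof}

\subsection{Positions of curves}\label{sec-pos}

Let $\Sigma$ be a chain of copies of $D$, separated by curves $c_i$. We write $[i,j]$ for the block between $c_i$ and $c_j$. Let $I$ be the monoid of types bounded by a multiple of $D$, and let $\hat I$ be its Grothendieck group. Two elements $a,b\in I$ have the same class in $\hat I$ if and only if $a+kD=b+kD$ for some $k$.

In $\#_\Z D$, the \emph{position} $\pos(c)\in\hat I$ of a curve $c$ separating the poles is the class of the block between $c_{-n}$ and $c$, minus $nD$, for large $n$. In $\#_\N D$, the position of a separating curve is the class of the side which does not contain $x$. The positions of two disjoint nested curves differ by the class of the block between them. It follows that
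$$\chi(g):=\pos(gc)-\pos(c)$$
does not depend on $c$, and defines a morphism $\chi:G_P\to\hat I$. We denote its kernel by $N$.

\section{Vanishing results}\label{sec-van}

\subsection{Quasimorphisms and translatable surfaces}

\begin{prop}\label{swindle}
If $\Sigma=\#_\Z D$, then $\tilde Q(G_P)=0$.
\end{prop}

\begin{proof}
Let $q$ be a homogeneous quasimorphism on $G_P$, of defect $\varepsilon$. Since $G_P/N$ is abelian, it suffices to prove that $q$ is bounded, hence zero, on $N$. We work with homeomorphisms. Recall that $q$ is invariant under conjugation and additive on commuting elements. Let $t$ be the translation sending $c_i$ to $c_{i+1}$, and set $u^{(k)}=t^kut^{-k}$.

\medskip\noindent\textbf{Step 1.} \emph{Let $(B_j)$ be disjoint blocks converging to $x$, and assume that $u_j^{(k)}$ is supported in $B_j$ for $0\leq k\leq n_j$. Then $u=\prod u_j$ and $v=\prod u_j^{(n_j)}$ satisfy $|q(u)-q(v)|\leq2\varepsilon$.}

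Indeed, $w=\prod_j\big(u_j^{(0)}u_j^{(1)}\cdots u_j^{(n_j-1)}\big)$ satisfies $wv=u\cdot twt^{-1}$.

\medskip\noindent\textbf{Step 2.} \emph{If $f$ is supported in $[0,\infty)$ and fixes pointwise infinitely many $c_n$ with $n>0$, then $|q(f)|\leq8\varepsilon$.}

Choose such curves $c_{m_j}$ with $m_0=0$ and $m_{j+1}>2m_j$. Separating the blocks $[m_j,m_{j+1}]$ according to the parity of $j$, we write $f$ as a product of two commuting elements of the form $f'=\prod_{j\geq1}f_j$, where $f_j$ is supported in $[a_j,b_j]$, $a_1\geq0$ and $a_{j+1}>2b_j$. We show that $|q(f')|\leq4\varepsilon$.

Let $\ell_j=\sum_{i\leq j}(b_i-a_i)\leq b_j$ and $n_j=a_{j+1}-b_j$. Define $h_1=f_1$ and $h_{j+1}=h_j^{(n_j)}f_{j+1}$. By induction $h_j$ is supported in $[b_j-\ell_j,b_j]$, and these blocks are disjoint. We have
$$\prod h_j=f'\cdot\prod h_j^{(n_j)},$$
and the two factors on the right commute. The blocks $B_j=[b_j-\ell_j,a_{j+1}]$ with $j$ of a given parity are disjoint. Step 1, applied once for each parity, gives the bound.

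\medskip\noindent\textbf{Step 3.} \emph{If $f$ is supported in $[0,\infty)$, then $|q(f)|\leq17\varepsilon$.}

For every $n$, there is a homeomorphism supported in some block $[0,n']$ which agrees with $f$ on $[0,n]$. To see it, choose $m$ so that $c_m$ is beyond $f(c_n)$, and let $a$ be the type of the block between these curves. Then $nD+a=mD$. So the block between $f(c_n)$ and $c_{m+n}$ has type $mD$, as does $[n,m+n]$, and we use (T1).

Let $k_0=0$, and assume that $k_j$ is defined. Let $h$, supported in $[0,k']$, agree with $f$ on $[0,k_j]$. Choose $l_j>k'$ with $f(c_{l_j})$ beyond $c_{k'}$. Let $h'$, supported in $[0,k'']$ with $k''>l_j$, agree with $f$ on $[0,l_j]$. Then $u_j=h^{-1}h'$ is supported in $[k_j,k'']$ and agrees with $f$ on $c_{l_j}$. Set $k_{j+1}=k''+1$. The product $u=\prod u_j$ fixes the curves $c_{k_j}$ pointwise, and $u^{-1}f$ fixes the curves $c_{l_j}$ pointwise. We apply Step 2 to both.

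\medskip\noindent\textbf{Step 4.} Let $f\in N$. For large $n$, the curve $f(c_0)$ cuts $[-n,n]$ into two blocks, both of class $nD$ in $\hat I$. After increasing $n$, both have type $nD$. So some $h$ supported in $[-n,n]$ agrees with $f$ on $c_0$. We get $f=hf^+f^-$, with $f^+$ and $f^-$ supported on the two sides of $c_0$. Step 3 applies to $f^+$, to a conjugate of $h$, and by symmetry to $f^-$. Hence $|q(f)|\leq53\varepsilon$.
\end{proof}

\subsection{Bounded acyclicity and telescoping surfaces}

A group has \emph{commuting $\Z$-conjugates} if for each finitely generated subgroup $H$ there is an element $t$ such that $H$ commutes with $t^pHt^{-p}$ for all $p\geq1$. Such a group is boundedly acyclic \cite[Theorem 1.3]{CFLM}. We also use the following criterion.

\begin{theo*}[{\cite[Theorem 2.3]{FMN}}]
Let $N$ act on a set $X$. Let $\X$ be a non empty invariant set of sequences of distinct elements of $X$, ordered by the subsequence relation $\preceq$. Assume that:
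\begin{enumerate}
\item $N$ acts transitively on $\X$, with boundedly acyclic stabilizers;
\item for every finite $\mathcal Q\subset\X$, with minimal elements $\mathbf x_1,\dots,\mathbf x_k$, there are $\mathbf y_J\in\X$, indexed by the non empty $J\subset\{1,\dots,k\}$ and increasing with $J$, such that $\mathbf y_J\preceq\mathbf x$ whenever $\mathbf x\in\mathcal Q$ and $\mathbf x_j\preceq\mathbf x$ for all $j\in J$.
\end{enumerate}
Then $N$ is boundedly acyclic.
\end{theo*}

\begin{prop}\label{acyclic}
Let $\Sigma=\#_\N D$ or $\#_\Z D$, with $D\#D\cong D$. Then $G_P$ is boundedly acyclic.
\end{prop}

\begin{proof}
It suffices to treat $N=\ker\chi$. The type $D$ has class zero in $\hat I$, and $a+D=D$ for every $a\in I$ of class zero. Since $D$ is not a sphere, it is not compact.

Fix blocks $R_0\supset R_1\supset\cdots$ of type $D$, such that $R_k$ is the union of $R_{k+1}$ and of two blocks of type $D$, one on each side. Consider the embeddings $e:R_k\to\Sigma$ onto blocks bounded by nested curves of position zero, with a specified side of $R_k$ facing $x$. A \emph{fat curve} is a class of such embeddings, two of them being identified if they are isotopic on some $R_l$.

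For $\#_\N D$, let $X$ be the set of fat curves, and let $\X$ consist of the sequences having representatives which are disjoint, arranged in order, and converge to $x$. For $\#_\Z D$, let $X$ be the set of pairs of fat curves, and require the order $\dots,e_2^-,e_1^-,e_1^+,e_2^+,\dots$, with $e_i^+$ converging to $x$ and $e_i^-$ to $y$. The complementary subsurfaces of the representatives, which we call \emph{gaps}, have class zero. So they have type $D$ after we replace each $R_k$ by $R_{k+1}$, and we always assume that this has been done.

\medskip\noindent\emph{Transitivity.} Represent two sequences by embeddings $e_i$ and $e_i'$ with the same domains. By (T1), the maps $e_i'e_i^{-1}$ extend over the gaps. The resulting homeomorphism fixes the poles and preserves position zero, so its class is in $N$.

\medskip\noindent\emph{Condition (2).} Pick terms in $\mathbf x_1,\dots,\mathbf x_k$ in cyclic order, each one disjoint from and beyond all those picked before. Let $\mathbf y_J$ consist of the terms picked in the $\mathbf x_j$ with $j\in J$. Each $R_l$ has ends, so the order of two disjoint fat curves can be read on the space of ends and does not depend on representatives. Condition (2) follows.

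\medskip\noindent\emph{Stabilizers.} Take finitely many elements fixing a sequence $(e_i)$. For suitable $k_i$, they all preserve the isotopy class of each embedding $e_i|_{R_{k_i}}$. The boundary curves form a locally finite family of disjoint, pairwise non isotopic curves. By the Alexander method \cite{HMV}, after increasing each $k_i$ by one to absorb boundary twists, our elements have representatives which are the identity on all the $e_i(R_{k_i})$. They are thus supported in the gaps.

Let $W$ be a gap with two boundary curves. Passing from $k_i$ to $k_i+1$ enlarges it to $A\cup W\cup A'$, where $A$ and $A'$ are blocks of type $D$. By (T1), there is $t_W$ supported in this union with $t_W(A)=A\cup W$ and $t_W(W\cup A')=A'$. Then $t_W^p(W)\subset A'$ for all $p\geq1$.

In $\#_\N D$ there is also one gap $W$ with a single boundary curve, which is enlarged to $W\cup A$. Choose a subsurface $V$ in the interior of $A$, of type $D$ and with one boundary curve, whose complement in $A$ has type $D$. Join $V$ to $W$ by a band and thicken, to get $W^+$. Both $W^+$ and $V$ have type $D$, and so do their complements in $W\cup A$. Hence some $t_W$ supported in $W\cup A$ maps $W^+$ to $V$, and $t_W^p(W)\subset V$ for all $p\geq1$.

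The product of the $t_W$ fixes the sequence. So the stabilizer has commuting $\Z$-conjugates.
\end{proof}

\section{Extension of cocycles from free groups}\label{sec-ext}

\subsection{Some cocycles on a free group}

Let $F$ be the free group of rank $4$, with its word metric. Cochains on $F$ are homogeneous and invariant. The space $H^2_b(F)$ has infinite dimension (Brooks; see \cite{Fri}). We say that an alternating $2$-cochain $\varphi$ is \emph{Lipschitz} if $\delta\varphi$ is bounded and if, for every $T$, $\varphi$ is bounded on the triples having two entries at distance at most $T$.

The classes in the next lemma are volume classes of the kind studied by Soma \cite{Som} and in \cite{FFPS}. We include a proof because we need the Lipschitz property.

\begin{lemma}\label{free}
\begin{enumerate}
\item The classes $[\delta\varphi]$ with $\varphi$ Lipschitz form an infinite dimensional subspace of $H^3_b(F)$.
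\item For $n=2,3$ there is $\xi_n\in H^n_b(F)$ such that, for every group $L$, the external product $v\mapsto v\times\xi_n$ is injective on $H^*_b(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $M$ be a closed hyperbolic $3$-manifold fibering over the circle, with fiber $S$ of genus $2$ \cite{Thu}. Let the monodromy fix a disk pointwise, and identify $F$ with the fundamental group of the complement of this disk. We get an automorphism $\psi$ of $F$ fixing the boundary word $w$. The group $F$ acts on $\mathbb H^3$ through $\pi_1(S)$, and some $\tau\in\pi_1(M)$ conjugates this action to its composition with $\psi$.

Lift the fibration to a smooth function $h:\mathbb H^3\to\R$, invariant under $F$, with $h\circ\tau=h+1$. Let $\eta$ be the lift of a closed $2$-form on $M$ with integral $1$ on $S$. Fix $o\in\mathbb H^3$. For a smooth $f:\R\to\R$ with bounded derivative, let $\varphi_f(a_0,a_1,a_2)$ be the integral of $f(h)\eta$ over the geodesic triangle with vertices $a_io$.

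The form $d(f(h)\eta)=f'(h)\,dh\wedge\eta$ is bounded, and geodesic tetrahedra have bounded volume. So $\delta\varphi_f$ is bounded. If a triangle has a side of bounded length issuing from $o$, its part outside the ball of radius $r$ around $o$ has area $O(e^{-r})$, while $f(h)=O(1+r)$ on this ball. So $\varphi_f$ is Lipschitz.

In the normalized bar complex of $F$, choose a $2$-chain $c$ with $\partial c=[w]$. It maps to a fundamental cycle of $\pi_1(S)$, whose straightening at $o$ is a cycle $Z$ in $\mathbb H^3/\pi_1(S)$; we choose the orientation so that $\int_Z\eta=1$. The straightenings of $\psi^mc$ at $o$ and at $\tau^mo$ differ by the boundary of a straight chain of norm at most $3\|c\|_1$, and the second one is $\tau^mZ$. Hence
$$\varphi_f(\psi^mc)=\int_Zf(h+m)\,\eta+O(1)=f(m)+O(1).$$
The cycles $z_m=\psi^mc-c$ have bounded norm, and are boundaries since $H_2(F)=0$. If $\delta\varphi_f$ has a bounded primitive, then $\varphi_f(z_m)$ is bounded, and so is $f(m)$. The functions $f(u)=(1+u^2)^{r/2}$ with $0<r\leq1$ therefore give independent classes.

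(2) We first find cocycles $\xi_n$ and $n$-chains $y_m$ such that
$$\|y_m\|_1=O(m),\qquad\|\partial y_m\|_1=O(1),\qquad\xi_n(y_m)=m+O(1).$$
For $n=3$, take $\xi_3=\delta\varphi_f$ with $f(u)=u$, and $y_m=\sum_{k<m}\psi^ky_1$ with $\partial y_1=z_1$. For $n=2$, take $\xi_2=\delta q$, where $q$ is a homogeneous quasimorphism with $q(w)=1$, and $y_m=mc-\sum_{j=1}^{m-1}[w^j|w]$, whose boundary is $[w^m]$.

Assume that $v\times\xi_n$ has a bounded primitive. Evaluating on the shuffle product $y\times y_m$, where $y$ is a chain of $L$, we get
$$|v(y)\,\xi_n(y_m)|\leq C\big(\|\partial y\|_1\|y_m\|_1+\|y\|_1\|\partial y_m\|_1\big).$$
Dividing by $m$ and letting $m\to\infty$ gives $|v(y)|\leq C'\|\partial y\|_1$ for all $y$. By the Hahn--Banach theorem, $v$ has a bounded primitive.
\end{proof}

\subsection{Overlapping families and sheets}

Fix a compact surface $S_0$ of genus at least $3$ or with at least $5$ boundary curves. Its mapping class group $\Mod(S_0)$, with the boundary not fixed, has no non trivial finite normal subgroup \cite[\S3.4]{FM}. It acts acylindrically on the curve graph $\Cc(S_0)$, which is hyperbolic \cite{MM,Bow}.

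By Maher \& Sisto \cite[Theorem 5]{MS}, four independent simple random walks of length $2n$ generate, with probability tending to $1$, a free group $F$ of rank $4$ with the following properties. The orbit map onto $A_0=F\cdot o\subset\Cc(S_0)$ is a quasi-isometry. Moreover $F$ is \emph{geometrically separated}: for every $R$, the $R$-neighborhoods of $A_0$ and $gA_0$ intersect in a set whose diameter is bounded independently of $g\notin F$. Each walk ends in a given subgroup of finite index $i$ with probability at least $1/i$. So we can fix such an $F$ which preserves each boundary curve. Being free, it lifts to a group of homeomorphisms supported in the interior of $S_0$.

\begin{definition}
Let $K\cong S_0$ be a standard subsurface, considered up to isotopy. A \emph{sheet} over $K$ is a pair $Y=(K,A)$, where $A\subset\Cc(K)$ is the image of $A_0$ under a homeomorphism $S_0\to K$. An \emph{overlapping family} is a set $\K$ of such subsurfaces, no two of which have disjoint representatives.
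\end{definition}

The stabilizer of $A_0$ in $\Mod(S_0)$ is $F$. So a sheet is identified with $F$ up to left translation. It inherits the word metric, a fixed left-invariant total order of $F$, and every invariant cochain $\varphi$ of $F$, which we denote by $\varphi_Y$. It also determines a numbering of the holes of $K$.

If $K\neq K'$ belong to an overlapping family, then $\partial K'$ cuts $K$ essentially. Otherwise $K$ could be isotoped into $K'$, and the two would be isotopic, since they are homeomorphic and standard.

Let $\nu$ be a locally finite multicurve cutting $K$. We denote by $\pi_Y(\nu)$ the set of nearest point projections on $A$ of the vertices of the subsurface projection $\pi_K(\nu)$. For another sheet $Y'=(K',A')$ over the same overlapping family, we set $\pi_Y(Y')=\bigcup_{a\in A'}\pi_Y(\partial K'\cup a)$. Finally, $d_Y^\pi(\cdot,\cdot)$ is the diameter of the union of two projections, in the word metric.

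\begin{lemma}\label{axioms}
There is $\theta$, depending only on $S_0$ and $F$, with the following property. Let $Y\neq Y'$ be sheets over an overlapping family $\K$. Let $\nu,\nu'$ be multicurves cutting every member of $\K$, or sheets over $\K$. Whenever the terms are defined:
\begin{enumerate}
\item $\pi_Y(\nu)$ has diameter at most $\theta$;
\item $\min\{d^\pi_Y(Y',\nu),d^\pi_{Y'}(Y,\nu)\}\leq\theta$;
\item if $\nu$ and $\nu'$ are finite multicurves or sheets, only finitely many sheets $X$ over $\K$ satisfy $d^\pi_X(\nu,\nu')>\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Nearest point projections on quasiconvex sets are coarsely Lipschitz, and $\pi_K(\nu)$ has diameter at most $3$. This gives (1) for multicurves. The set $\pi_Y(Y')$ is uniformly bounded by geometric separation if $K=K'$, and because each $\pi_K(\partial K'\cup a)$ contains $\pi_K(\partial K')$ if $K\neq K'$. We may thus replace a sheet $\nu$ by one of its multicurves in (2) and (3).

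If $K=K'$, then (2) is the usual inequality for two quasiconvex subsets of a hyperbolic space with bounded projections on each other (see \cite[\S4.5]{DGO}). If $K\neq K'$, it follows from Behrstock's inequality, which bounds the smaller of $d_K(\partial K',\nu)$ and $d_{K'}(\partial K,\nu)$ by a universal constant. For (3), only finitely many $K$ have $d_K(\nu,\nu')$ above a universal constant. These two facts are \cite[Lemmas 5.2 and 5.3]{BBF}; see \cite[\S2]{HQR} for infinite type. Finally, over a given $K$, a sheet with large $d^\pi_X(\nu,\nu')$ follows a long subsegment of a fixed geodesic from $\pi_K(\nu)$ to $\pi_K(\nu')$. By geometric separation, each long subsegment is followed by at most one sheet.
\end{proof}

\subsection{Summing a cocycle over the sheets}

Let $\K$ be an overlapping family. By Lemma~\ref{axioms}, its sheets satisfy the projection axioms of \cite{BBF}. Bestvina, Bromberg, Fujiwara \& Sisto \cite[Theorem 4.1 and its proof]{BBFS} replace such projections by non empty sets $\pi'_Y(X)$ in the $\theta$-neighborhood of $\pi_Y(X)$, so that $\pi'_W(X)=\pi'_W(Y)$ as soon as $\pi'_Y(X)\cup\pi'_Y(W)$ has diameter greater than $\kappa=11\theta$. Their construction involves no choice, so it commutes with homeomorphisms from one family to another.

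Let $p_Y(X)$ be the smallest element of the finite set $\pi'_Y(X)$, and let $d_Y(X,W)$ be the distance between $p_Y(X)$ and $p_Y(W)$. Then
\begin{equation}\label{strong}
d_Y(X,W)>\kappa\quad\Longrightarrow\quad p_W(X)=p_W(Y),
\end{equation}
and for given $X,W$ only finitely many $Y$ satisfy $d_Y(X,W)>\kappa$. Let $Z(\K)$ be the disjoint union of the sheets over $\K$. We extend $p_Y$ to a map $Z(\K)\to Y$, equal to the identity on $Y$ and to the constant $p_Y(X)$ on every other sheet $X$.

Let $\alpha\in H^n_b(F)$, with $n\geq2$. Since $H^n(F)=0$, it is represented by $\omega=\delta\varphi$ with $\varphi$ alternating. There are finitely many orbits of tuples of diameter at most $2\kappa$. After a bounded change, we may therefore assume that $\varphi$, and hence $\omega$, vanishes on these tuples. On $Z(\K)$, define
$$\Phi_\K=\sum_Yp_Y^*\varphi_Y,\qquad\Omega_\K=\delta\Phi_\K=\sum_Yp_Y^*\omega_Y.$$
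These sums are finite on each tuple. On tuples contained in one sheet $Y$, they reduce to $\varphi_Y$ and $\omega_Y$.

\begin{lemma}\label{count}
On each tuple, at most $5\binom{n+1}{2}$ terms of $\Omega_\K$ are non zero. In particular $\Omega_\K$ is bounded independently of $\K$.
\end{lemma}

\begin{proof}
If $Y$ contributes, then the $n+1\geq3$ projections on $Y$ are distinct, and two of them are more than $2\kappa$ apart. It thus suffices to fix sheets $X_0,X_1,X_2$ and to show that at most two other sheets $Y$ satisfy
$$d_Y(X_0,X_1)>2\kappa\quad\text{and}\quad p_Y(X_2)\notin\{p_Y(X_0),p_Y(X_1)\}.$$
Let $Y\neq Y'$ be two of them. For some $i\in\{0,1\}$ we have $d_Y(X_i,Y')>\kappa$, so $p_{Y'}(Y)=p_{Y'}(X_i)$ by \eqref{strong}. Hence $p_{Y'}(Y)\neq p_{Y'}(X_2)$, and \eqref{strong} gives $d_Y(X_2,Y')\leq\kappa$. Symmetrically, $p_Y(Y')$ is $p_Y(X_0)$ or $p_Y(X_1)$. So $p_Y(Y')=p_Y(X_{e(Y)})$, where $e(Y)\in\{0,1\}$ is the unique index with $d_Y(X_2,X_{e(Y)})\leq\kappa$.

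Now $d_Y(X_{1-e(Y)},Y')>2\kappa$, so $p_{Y'}(Y)=p_{Y'}(X_{1-e(Y)})$. This means that $e(Y')=1-e(Y)$. Three sheets cannot satisfy this pairwise.
\end{proof}

\subsection{Products}

Let $L_0$ be a subgroup of $G$, let $Y$ be a sheet, and let $L$ be its stabilizer in $L_0$. The action of $L$ on $Y$ is a morphism $\rho:L\to F$. Every class $\beta\in H^q_b(L)$ is represented by a bounded $L$-invariant cocycle on $L_0^{q+1}$. Translating it, we get an equivariant family of bounded cocycles $\beta_X$ on $L_0^{q+1}$, indexed by $X\in L_0Y$.

\begin{lemma}\label{relative}
Assume that $Y$ lies over $K$ and that $L_0K$ is an overlapping family. For $\alpha\in H^n_b(F)$ with $n\geq2$, and $\beta\in H^q_b(L)$, the class $\rho^*\alpha\smile\beta$ extends to $L_0$. If $q=0$, it has an exact extension.
\end{lemma}

\begin{proof}
Let $z\in Y$ correspond to $1\in F$. By Lemma~\ref{count},
$$(g_0,\dots,g_{n+q})\longmapsto\sum_{X\in L_0Y}\omega_X(p_Xg_0z,\dots,p_Xg_nz)\,\beta_X(g_n,\dots,g_{n+q})$$
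is a bounded invariant cocycle. On $L$, only $X=Y$ contributes. If $q=0$, replacing $\omega$ by $\varphi$ gives an invariant primitive.
\end{proof}

\begin{lemma}\label{tower}
Let $Y_1$ be a sheet over a standard subsurface $K_1$, let $L_1$ be its stabilizer in $G$, and let $k\geq1$. There is a morphism $\Delta:F^k\to L_1$, with values in compactly supported classes, such that:
\begin{enumerate}
\item $\rho\circ\Delta$ is the first projection;
\item for all $\alpha_2,\dots,\alpha_k\in H^*_b(F)$ of degrees at least $2$, there is $\beta\in H^*_b(L_1)$ with $\Delta^*\beta=1\times\alpha_2\times\dots\times\alpha_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose inductively a hole $V_j$ of $K_j$ of infinite type, with $V_j\subset V_{j-1}$, and a standard subsurface $K_{j+1}\subset V_j$ having $\partial V_j$ as a boundary curve. Choose a sheet $Y_{j+1}$ over $K_{j+1}$, using this subsurface as the model $S_0$, and let $L_{j+1}$ be its stabilizer in $L_j$. Let $\Delta$ make the $j$-th factor act in the interior of $K_j$. Its image lies in $L_k$, and its action on $Y_j$ is the $j$-th projection.

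The group $L_j$ preserves each hole of $K_j$. So the members of $L_jK_{j+1}$ all lie on the same side of their common boundary curve $\partial V_j$, and they form an overlapping family. Starting from $1\in H^0_b(L_k)$, we apply Lemma~\ref{relative} successively to $\alpha_k,\dots,\alpha_2$.
\end{proof}

\section{Non trivial quasimorphisms and bounded classes}\label{sec-non}

\begin{prop}\label{extension}
Assume that $\Sigma$ is not telescoping, and let $k\geq1$. There is a morphism $\Delta:F^k\to G$ such that the image of $\Delta^*$ contains every product $\alpha_1\times\dots\times\alpha_k$ of classes $\alpha_j\in H^*_b(F)$ of degrees at least $2$. If $k=1$ and $\Sigma$ is not translatable, then $\alpha_1$ is the pullback of an exact class.
\end{prop}

If some compact set is non displaceable, it lies in a standard subsurface $K_1$, and $GK_1$ is an overlapping family. The proposition then follows from Lemma~\ref{tower} and from Lemma~\ref{relative} with $L_0=G$.

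We assume from now on that every compact set is displaceable. By Proposition~\ref{structure}, (A) or (B) holds and $I(x)$ has no largest element. The model $S_0$ is now the five-holed sphere.

\subsection{Overlapping families near a pole}

We construct a group of mapping classes $G'$, a morphism $\sigma:G'\to\R$, standard five-holed spheres $K_0,K_1,\dots$ with disjoint interiors and converging to $x$, and overlapping families $\K_s\ni K_{\lfloor s\rfloor}$ for real $s\geq0$, such that
\begin{equation}\label{asympt}
\text{for each }g\in G',\qquad g\K_s=\K_{s+\sigma(g)}\quad\text{for all large }s.
\end{equation}
In the first two cases below, $\sigma=0$ and $\K_s=\K_{\lfloor s\rfloor}$.

We will use the following observation. If two disjoint standard subsurfaces both separate two given ends $u$ and $x$, then, for one ordering $K,K'$ of the two, the hole of $K'$ containing $u$ contains all the holes of $K$ except the one containing $x$.

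\subsubsection*{First case: \emph{(A)} holds}
Remove a point $u$ from $\Sigma$, and let $G'$ be the stabilizer of the puncture $u$ in $\MCG(\Sigma\setminus\{u\})$. It surjects onto $G$. The kernel consists of point pushing maps, which have compact support in $\Sigma$.

Take a small neighborhood $U_i$ of $x$ avoiding $u$, and let $b_i$ be the type of its complement in $\Sigma$. There is $a_i\in I(x)$ with $a_i\not\leq b_i$. Since $3a_i\in I(x)$, we can find $K_i\subset U_i$ whose holes are the complement of $U_i$, a neighborhood of $x$, and three subsurfaces of type $a_i$. We choose $U_{i+1}$ disjoint from $K_i$. Let $\K_i=G'K_i$. Two disjoint members would give $a_i\leq b_i$ by the observation, so $\K_i$ is an overlapping family.

\subsubsection*{Second case: \emph{(B)} holds, and no element of $I(x)$ has a multiple above every other}
Let $G'$ be the stabilizer of $x$ and $y$. Choose nested curves $c_i$ separating the poles, converging to $x$ as $i\to+\infty$ and to $y$ as $i\to-\infty$. Let $W_i$ be the block between $c_{-i}$ and $c_i$. If $\Sigma$ has positive genus, we arrange that $W_1$ does.

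For $i\geq1$, let $E_i$ be the set of ends, other than the poles, which are not in the $G$-orbit of an end of $W_i$. It is not empty. Otherwise, by compactness and (T2), every element of $I(x)$ would be bounded by a multiple of $[W_i]$. Being invariant, $E_i$ accumulates at $x$. Let $E_i^-$ be its part on the $y$-side of $c_0$. For $g\in G'$, the sets of ends on the $y$-sides of $c_0$ and $g(c_0)$ differ only by ends of $W_i$ when $i$ is large. Then $gE_i^-=E_i^-$.

Let $\K_i$ be the set of standard five-holed spheres such that the poles lie in different holes, the hole containing $y$ meets $E_i$ exactly in $E_i^-$, and some hole containing no pole meets $E_i$. This family is overlapping by the observation, and \eqref{asympt} holds. It has a member $K_i$ on the $x$-side of $c_i$: take $c_i$ as a boundary curve, and put points of $E_i$ in the three holes containing no pole. We pass to a subsequence, indexed again by $i\geq0$, so that the $K_i$ are disjoint.

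\subsubsection*{Third case: \emph{(B)} holds and $\Sigma=\#_\Z D$, with $I(x)=I$}
By Proposition~\ref{structure}, this is the remaining case. We never have $(n+1)D\leq nD$, since $nD$ would then be a largest element of $I$. Tarski's theorem \cite[Theorem 9.1]{Wag} states that, under this condition on an element $D$ of a commutative monoid, there is an additive map to $[0,\infty]$ taking a positive finite value at $D$. We get an additive map $\lambda:I\to[0,\infty)$ with $\lambda(D)=1/3$, which extends to $\hat I$.

Let $G'=G_P$ and $\sigma=\lambda\circ\chi$. Let $\K_s$ be the set of standard five-holed spheres such that $y$ and $x$ lie in different holes, bounded by curves $c$ and $c'$ with
$$\lambda(\pos c)\leq s<\lambda(\pos c').$$
Since $\lambda\geq0$ on $I$, this family is overlapping, and \eqref{asympt} holds. We take for $K_i$ a five-holed sphere bounded by $c_{3i}$, $c_{3i+3}$ and three curves enclosing subsurfaces of type $D$.

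\subsection{Averaging: end of the proof of Proposition~\ref{extension}}

Partition $\N$ into sets $J_1,\dots,J_k$, each containing arbitrarily long intervals. The set $\{s\geq0:\lfloor s\rfloor\in J_j\}$ contains a translate of every finite subset of $\R$. So it has mass $1$ for some translation invariant mean $m_j$ on the discrete group $\R$. This mean only depends on the values of a function for large $s$.

Identify each $K_i$ with $S_0$. We get a sheet $Y_i$ over $K_i$ and a point $z_i\in Y_i$ corresponding to $1\in F$. Let $\Delta:F^k\to G'$ make the $j$-th factor act simultaneously in all the $K_i$ with $i\in J_j$. Note that $\sigma\circ\Delta=0$. For $g\in G'$ and large $s$, set
$$z_s(g)=g\,z_{\lfloor s-\sigma(g)\rfloor}\in Z(\K_s),\qquad\text{so that}\quad z_s(hg)=h\,z_{s-\sigma(h)}(g).$$
Let $\Omega_{\K_s}$ be built from the class $\alpha_j$, of degree $n$, and define
$$\Omega_j(g_0,\dots,g_n)=m_j\big(s\mapsto\Omega_{\K_s}(z_s(g_0),\dots,z_s(g_n))\big).$$
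This is a bounded cocycle by Lemma~\ref{count}. It is $G'$-invariant by \eqref{asympt} and the invariance of $m_j$. If $\lfloor s\rfloor\in J_j$, then $z_s(\Delta(f_1,\dots,f_k))$ is the point $f_j$ of the sheet $Y_{\lfloor s\rfloor}$. Hence $\Delta^*\Omega_j$ represents the pullback of $\alpha_j$ by the $j$-th projection, and $\Omega=\Omega_1\smile\dots\smile\Omega_k$ pulls back to $\alpha_1\times\dots\times\alpha_k$.

If $\Sigma$ is not translatable, we are in one of the first two cases and $\sigma=0$. Extend $m_1$ to a linear form on the space of all germs at $+\infty$ of real functions. Applying it to $\Phi_{\K_s}$ in place of $\Omega_{\K_s}$, we get an invariant primitive of $\Omega_1$. So $\Omega_1$ is exact.

It remains to pass from $G'$ to $G$. In the first case, an element $h$ of the kernel of $G'\to G$ fixes $z_i$ for large $i$. So $z_s(gh)=z_s(g)$ for large $s$, and all our cochains descend to $G$.

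In the other cases $G'$ has index at most $2$ in $G$. If the index is $2$, let $r$ exchange the poles. The transfer of $[\Omega]$ to $G$ restricts on $G'$ to the sum of $[\Omega]$ and of its conjugate by $r$, and it is exact if $[\Omega]$ is. The group $r\Delta(F^k)r^{-1}$ is supported away from a neighborhood of $x$. So $\sigma$ vanishes on it, it fixes $z_i$ for large $i$, and $\Omega$ vanishes on it. The transfer therefore has the same pullback by $\Delta$ as $[\Omega]$. \qed

\subsection{Dimension of the bounded cohomology}

\begin{theo}\label{thm-all}
If $\Sigma$ is not telescoping, then $H^n_b(G)$ has infinite dimension for every $n\geq2$.
\end{theo}

\begin{proof}
Write $n=n_1+2(k-1)$ with $n_1\in\{2,3\}$. By Lemma~\ref{free}, the classes $v\times\xi_2\times\dots\times\xi_2$ with $v\in H^{n_1}_b(F)$ form an infinite dimensional subspace of $H^n_b(F^k)$. By Proposition~\ref{extension}, it lies in the image of $H^n_b(G)$.
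\end{proof}

\begin{theo}\label{thm-qm}
If $\Sigma$ is translatable or telescoping, then $\tilde Q(G)=0$. In all other cases $\tilde Q(G)$ has infinite dimension.
\end{theo}

\begin{proof}
If $\Sigma$ is neither translatable nor telescoping, then $\tilde Q(G)$ surjects onto $H^2_b(F)$ by Proposition~\ref{extension}. Otherwise we use Lemma~\ref{alternative}. If $G$ preserves the poles, then $G_P$ has index at most $2$, and we conclude with Proposition~\ref{swindle} or Proposition~\ref{acyclic}. In case (C), we have $H^2_b(G)=0$ by Lemma~\ref{double} below.
\end{proof}

\section{Bounded classes on the sphere minus a Cantor set and its relatives}\label{sec-cantor}

\subsection{The action on the orbit of a pole}

Assume that (C) holds, and let $O=Gx$. Consider the double complex
$$C^{p,q}=\ell^\infty(O^{p+1}\times G^{q+1})^G.$$
For fixed $q$, it is a resolution of $\ell^\infty(G^{q+1})^G$: a contracting homotopy inserts the point $g_0x$. So its total cohomology is $H^*_b(G)$. Monod \& Nariman \cite{MN} use a similar complex for the homeomorphisms of spheres in low degree.

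\begin{lemma}\label{double}
We have $H^2_b(G)=H^3_b(G)=0$. Moreover, let $q\geq2$ and let $\Theta\in C^{2,q}$ be closed for both differentials. If for some $x_0,x_1,x_2\in O$ the cocycle $\Theta(x_0,x_1,x_2;\cdot)$ is non trivial in the bounded cohomology of their common stabilizer, then $\Theta$ is non trivial in $H^{q+2}_b(G)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{caseC}, $G$ has finitely many orbits on $O^{p+1}$, indexed by the patterns of equalities. In the spectral sequence obtained by first differentiating in $q$, the term $E_1^{p,q}$ is the sum of the spaces $H^q_b$ of their stabilizers. By Lemma~\ref{caseC} and Proposition~\ref{acyclic}, stabilizers of one or two points are boundedly acyclic. So $E_1^{p,q}=0$ if $q>0$ and $p\leq1$. We also have $E_1^{p,1}=0$, since $H^1_b$ always vanishes. Finally $E_2^{p,0}=0$ for $p>0$: a contracting homotopy inserts a point distinct from all the others.

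This proves the first assertion. For the second, $\Theta$ is non zero in $E_1^{2,q}$ and survives, since the only differentials with this target come from $E_1^{1,q}$ and $E_2^{0,q+1}$, which vanish.
\end{proof}

\subsection{A cocycle built from triples of ends}

\begin{prop}\label{five}
In case \emph{(C)}, $H^n_b(G)$ has infinite dimension for $n=5$ and for every $n\geq7$.
\end{prop}

\begin{proof}
Let $K_1$ be a five-holed sphere with a point of $O$ in each hole. Let $Y_1=(K_1,A_1)$ be a sheet, and let $L_1$ be its stabilizer in $G$. Write $q=n-5$ as a sum, possibly empty, of terms $n_2,\dots,n_k\in\{2,3\}$. Lemma~\ref{tower} gives $\Delta:F^k\to L_1$ and $\beta\in H^q_b(L_1)$ with
$$\Delta^*\beta=1\times\xi_{n_2}\times\dots\times\xi_{n_k}.$$
As before, $\beta$ gives an equivariant family of bounded cocycles $\beta_Y$ on $G^{q+1}$, for $Y\in GY_1$.

A sheet $Y\in GY_1$ numbers the five holes of its subsurface. Let $c_Y(x_0,x_1,x_2)$ be the cyclic orientation of the numbers of the holes containing these three ends; it is $0$ if two of them lie in the same hole and $\pm1$ otherwise. This is a cocycle on $O$. For a fixed triple, the sheets with $c_Y\neq0$ lie over an overlapping family. Indeed, if $K'$ lies in a hole of $K$ and $K$ separates the three ends, then two of them lie in the same hole of $K'$.

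Fix a locally finite pants decomposition $\Pi$ of $\Sigma$ containing $\partial K_1$ and a curve $a\in A_1$. For all $g\in G$, the multicurve $g\Pi$ cuts every five-holed sphere in $GK_1$. Let $r_Y(g)$ be the smallest element of $\pi_Y(g\Pi)$. We use here the original projections, which do not depend on the choice of an overlapping family.

Let $\varphi$ be a Lipschitz $2$-cochain on $F$. After a bounded change, it vanishes on the triples having two entries at distance at most $3\theta$. Let $\omega=\delta\varphi$, and define
\begin{multline*}
\Theta(x_0,x_1,x_2;g_0,\dots,g_{3+q})\\
=\sum_{Y\in GY_1}c_Y(x_0,x_1,x_2)\;\omega_Y\big(r_Y(g_0),\dots,r_Y(g_3)\big)\;\beta_Y(g_3,\dots,g_{3+q}).
\end{multline*}

\medskip\noindent\emph{The sum has at most four non zero terms.} It suffices to show that, over an overlapping family, at most one sheet $Y$ has $r_Y(g_0),r_Y(g_1),r_Y(g_2)$ pairwise more than $3\theta$ apart. Let $Y$ be such a sheet and let $Y'\neq Y$. At most one index $i$ satisfies $d^\pi_Y(Y',g_i\Pi)\leq\theta$. For the two other indices, Lemma~\ref{axioms} gives $d^\pi_{Y'}(Y,g_i\Pi)\leq\theta$, so the corresponding points $r_{Y'}(g_i)$ are at most $2\theta$ apart.

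It follows that $\Theta$ is bounded. It is invariant, and it is closed for both differentials because each term is.

\medskip\noindent\emph{The class is non trivial.} Choose $x_0,x_1,x_2\in O$ with $c_{Y_1}(x_0,x_1,x_2)=1$. The group $\Delta(F^k)$ has compact support, so it fixes these ends. For $g$ in this group, $g\Pi$ contains $\partial K_1\cup ga$, with $ga\in A_1$. So if $Y\neq Y_1$ and $c_Y(x_0,x_1,x_2)\neq0$, then $\pi_Y(g\Pi)$ meets $\pi_Y(Y_1)$. All the points $r_Y(g)$ are then within $3\theta$ of each other, and $Y$ does not contribute. On the other hand $r_{Y_1}(g)=\rho(g)\,r_{Y_1}(1)$. Hence
$$\Delta^*\big[\Theta(x_0,x_1,x_2;\cdot)\big]=[\delta\varphi]\times\xi_{n_2}\times\dots\times\xi_{n_k}.$$
The construction is linear in $\varphi$. By Lemmas~\ref{free} and~\ref{double}, the classes of the cocycles $\Theta$ span an infinite dimensional subspace of $H^{5+q}_b(G)$.
\end{proof}

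\begin{theo}\label{thm-tel}
Let $\Sigma$ be telescoping.
\begin{enumerate}
\item If $\Sigma\#\Sigma\not\cong\Sigma$, then $G$ is boundedly acyclic.
\item If $\Sigma\#\Sigma\cong\Sigma$, then $H^2_b(G)=H^3_b(G)=0$, and $H^n_b(G)$ has infinite dimension for $n=5$ and for every $n\geq7$.
\end{enumerate}
\end{theo}

\begin{proof}
We use Lemma~\ref{alternative}. In the first case, $G_P$ has index at most $2$ in $G$ and Proposition~\ref{acyclic} applies. In the second case (C) holds, and we apply Lemma~\ref{double} and Proposition~\ref{five}.
\end{proof}

\begin{remark}
The argument does not reach degrees $4$ and $6$, which would call for a class of degree $2$ in place of $[\delta\varphi]$. To bound the sum of such a class over the sheets we needed the modified projections of Lemma~\ref{count}. These depend on the overlapping family, hence on the triple of ends, and we lose the cocycle relation on $O$.
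\end{remark}

\end{document}
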